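\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\f}{\mathsf f}
\newcommand{\K}{\mathsf K}
\newcommand{\T}{\boldsymbol T}
\newcommand{\Q}{\boldsymbol Q}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\red}{red}

\title{Hecke operators on Tate curves and\\ a two-parameter deformation of the Verlinde algebra}
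\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be a Tate elliptic curve over a $p$-adic field $F$. We diagonalise, for every $N$, the Baxter operators of the $N$-particle elliptic Calogero--Moser system over $F$. These integral operators arise in the analytic Langlands programme as Hecke operators for $GL_N$ on $E$ with one mirabolic point. Their eigenspaces are labelled by $N$-dimensional representations of the Weil group of $F$ which satisfy Bethe ansatz equations. The scattering matrix is a ratio of Rankin--Selberg $\gamma$-factors, and the eigenvalues are theta series of Godement--Jacquet $\gamma$-factors. The result covers the whole Hilbert space, with no restriction on the ramification, the residue characteristic or the modulus of $E$. The states in each inertial class are counted by tuples of plane partitions. They form a tensor product of two-parameter deformations of the Verlinde algebra, which degenerate to Korff's deformation when the residue field becomes infinite. The proof identifies the mirabolic orbital integrals of all $p$-adic general linear groups with a shuffle algebra, and the states on the Tate curve with its twisted cocentre.
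\end{abstract}

\section{Introduction}

The Verlinde algebra of $\widehat{\mathfrak{sl}}(n)$ at level $k$ is a finite-dimensional quotient of the ring of symmetric polynomials in $k$ variables. Korff \cite{Korff} deformed it by imposing on the spherical Hecke algebra of $GL_k$ the Bethe ansatz equations
\begin{equation}\label{qboson}
y_i^n=\prod_{j\ne i}\frac{ty_i-y_j}{y_i-ty_j},\qquad i=1,\dots,k,
\end{equation}
of the $q$-boson chain with $n$ sites, and related the result to the Bethe/gauge correspondence \cite{NS}. The spherical Hecke algebra is just one component of the Bernstein centre of a $p$-adic general linear group. Here we impose Bethe ansatz equations on the entire Bernstein centre, and we show that this solves a spectral problem of the analytic Langlands programme.

\subsection{Review of previous results}

For a curve over a local field $F$, Hecke operators act on half-densities on the $F$-points of the moduli space of bundles \cite{Kon,EFK1,BrK1}. The main problem is to describe their joint spectrum. Over $\mathbb R$ and $\mathbb C$ they commute with the quantum Hitchin Hamiltonians and play the role of Baxter's $Q$-operator, and the spectrum is expected to consist of opers obeying a reality condition \cite{EFK3}.

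Over a $p$-adic field there are no differential equations, and the published results describe parts of the spectrum. Compactness is known for $PGL_2$ on $\mathbb P^1$ with parabolic points \cite{EFK2}. Some eigenvalues are related to the reduction of the curve \cite{Kon,BrK1,BKPW}. Recently Braverman and Kazhdan attached Hecke eigenvalues on $\mathbb P^1$ with two framed points to square-integrable representations \cite{BrK2}. We have not found in the literature a description of the whole spectrum in arbitrary rank.

We treat elliptic curves with split multiplicative reduction and one marked point, at which a line is chosen in the fibre. The corresponding Hitchin system is the elliptic Calogero--Moser system \cite{GN}. Over $\mathbb R$, Nekrasov and Shatashvili \cite{NS} predicted that it is solved by Bethe ansatz equations built from Gamma functions and corrected by an instanton series. We shall see that over a $p$-adic field the uncorrected equations are exact.

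\subsection{Hecke operators on a Tate curve}

Let $F$ be a finite extension of $\mathbb Q_p$ with ring of integers $\mathcal O$, uniformiser $\varpi$ and residue field of order $q$. Extend $|x|=q^{-\val x}$ to $\bar F$, and fix an additive character $\psi$ of conductor $\mathcal O$. Let $\tau\in F^\times$ with $n=\val\tau\ge1$, and let $E=\mathbb G_m/\tau^{\mathbb Z}$. Fix a coupling constant $s$ and set
\[
\operatorname{Re}s=\tfrac12,\qquad t=q^{-s},\qquad \bar t=q^{s-1}=(qt)^{-1}.
\]
Let $\mathcal D_N$ be the set of squarefree polynomials $D=\prod_{i=1}^N(z-x_i)\in F[z]$ with $\det D:=\prod x_i\neq0$. We call the numbers $\val x_i\in\mathbb Q$ the \emph{slopes} of $D$. We use the measure
\[
d^\times D=|\disc D|^{-1/2}|\det D|^{-1}dD,
\]
where $dD$ is the Haar measure on the coefficients. The polynomials with slopes in $[0,n)$ are the reduced effective divisors of degree $N$ on $E$. We denote their $L^2$-space by $\cH_N=L^2((\Sym^NE)(F))$.

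The function $\vartheta(x)=|1-x|\,|x|^{-1/2}q^{-(\val x)^2/2n}$, defined for $|\val x|<n$, descends to $E(\bar F)$. Put
\begin{equation}\label{kernel}
K(D',D)=\gamma_D\left(\frac{\prod_{i<j}\vartheta(x_i/x_j)\,\vartheta(x'_i/x'_j)}{\prod_{i,j}\vartheta(x_i/x'_j)}\right)^{1-s}.
\end{equation}
Here $\gamma_D$ is the product of Tate's factors $\gamma(s,1,\psi\circ\tr)$ over the fields composing $F[z]/(D)$. It has modulus one, and equals $1$ when $s=\frac12$. For a quasi-character $\chi$ of $F^\times$, the \emph{transfer matrix} $\T(\chi)$ is the operator on $\cH_N$ with kernel
\[
K(D',D)\,\varphi_\chi\!\left(\frac{\det D'}{\det D}\right),\qquad
\varphi_\chi(x)=\sum_{m\in\mathbb Z}\chi(x\tau^m)\,q^{(s-1)\val(x\tau^m)^2/2n}.
\]
The theta functions $\varphi_\chi$ span the locally constant functions on $E(F)$.

\begin{remark}\label{hecke}
We sketch the geometric meaning of \eqref{kernel}; it is not used in the proofs. A generic bundle of rank $N$ and degree $0$ on $E$ is a sum of line bundles. The moduli spaces of such bundles with a line, or with a hyperplane, in one fibre are therefore birational to $\Sym^NE$. The second space is also the moduli space of bundles of degree $-1$ with a line. The Hecke correspondence between them at $x\in E(F)$ consists of the disjoint pairs $(D,D')$ with $\det D'/\det D=x$. On a pair of complete linear systems, the canonical kernel of \cite{EFK1} is then a multiple of the half-density $|\Res(D,D')|^{-1/2}$. This is \eqref{kernel} for $s=\frac12$. Thus, up to a normalisation depending only on $x$, the $\T(\chi)$ are the Hecke operators integrated against test functions of $x$.
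\end{remark}

\subsection{The Bethe ansatz: Galois parameters}

By a \emph{parameter} we mean a semisimple smooth complex representation $\sigma=\sigma_1\oplus\dots\oplus\sigma_k$ of the Weil group of $F$, with $\sigma_i$ irreducible. We regard $\det\sigma_i$ as a character of $F^\times$. The Bethe ansatz equations are
\begin{equation}\label{bae}
\det\sigma_i(\tau)=\prod_{j\neq i}
\frac{\gamma(1,\sigma_i^\vee\otimes\sigma_j)\,\gamma(s,\sigma_j^\vee\otimes\sigma_i)}
{\gamma(s,\sigma_i^\vee\otimes\sigma_j)\,\gamma(1,\sigma_j^\vee\otimes\sigma_i)},\qquad i=1,\dots,k.
\end{equation}

To make them explicit, let $\rho$ be an \emph{inertial class}, that is, an orbit of irreducible representations under unramified twists. Let $d=d_\rho$ be their dimension, and let $r=r_\rho$, a divisor of $d$, be the number of unramified characters fixing them. Choose a unitary $\sigma_\rho\in\rho$ with $\det\sigma_\rho(\tau)=1$, and give $\sigma_\rho\otimes\chi$ the coordinate $y=\chi(\varpi)^r$. The $\varepsilon$-factors cancel in \eqref{bae}, so different classes do not interact. Within one class, after clearing denominators, we get
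\begin{equation}\label{bae2}
y_i^{nd/r}\prod_{j\ne i}\ \prod_{\eta=t,\bar t,q}(y_i-\eta^ry_j)=\prod_{j\ne i}\ \prod_{\eta=t,\bar t,q}(\eta^ry_i-y_j).
\end{equation}
Call $\sigma$ \emph{regular} if $y_i/y_j\notin\{1,t^r,\bar t^{\,r},q^r\}$ whenever $i\ne j$ belong to the same class. A \emph{block} $\Omega$ is the set of parameters with a prescribed number $k_\rho$ of constituents in each class $\rho$.

\begin{theorem}[completeness of the Bethe ansatz]\label{main}
The operators $\T(\chi)$ are bounded. There is an orthogonal decomposition $\cH_N=\widehat\bigoplus_\sigma\cH_\sigma$ into finite-dimensional spaces, indexed by the parameters of dimension $N$, with the following properties.
\begin{enumerate}
\item[(1)] On $\cH_\sigma$ the operator $\T(\chi)$ is the scalar
\begin{equation}\label{eigen}
T_\sigma(\chi)=\sum_{m\in\mathbb Z}\chi(\tau)^m\,|\tau|^{(1-s)m^2/2}\,
\frac{\gamma\big(s+(m+\frac12)(1-s),\,\sigma\otimes\chi\big)}{\gamma\big((m+\frac12)(1-s),\,\sigma\otimes\chi\big)} .
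\end{equation}
In particular, the poles in $\chi$ of the individual terms cancel when $\cH_\sigma\neq0$.
\item[(2)] If $\cH_\sigma\ne0$, then $\sigma$ satisfies \eqref{bae2}. If $\sigma$ is a regular solution, then $\dim\cH_\sigma=1$.
\item[(3)] For every block $\Omega$,
\[
\sum_{\sigma\in\Omega}\dim\cH_\sigma=\prod_\rho\Big(\text{coefficient of }x^{k_\rho}\text{ in }\prod_{m\ge1}(1-x^m)^{-m\,nd_\rho/r_\rho}\Big).
\]
\end{enumerate}
\end{theorem}

Each factor in (3) counts $(nd_\rho/r_\rho)$-tuples of plane partitions. The product is also the number of tempered representations $\delta_1\times\dots\times\delta_l$ of $GL_N(F)$ in the block $\Omega$ for which the central character of each square-integrable factor $\delta_i$ is trivial on $\tau$.

\subsection{The two-parameter Verlinde algebra}

The multiplicities of all solutions, regular or not, are determined by an explicit finite-dimensional module. For $\lambda\in\mathbb Z^k$ set
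\begin{equation}\label{c}
\mathcal R_\lambda=\sum_{w\in\mathfrak S_k}w\Big(y^\lambda\prod_{i<j}c(y_i,y_j)\Big),\qquad
c(y,y')=\frac{(y-y'/q)(y'-\bar ty)}{(y-ty')(y'-y)} .
\end{equation}
Let $\mathcal A_k(q,t)$ be the span of these rational functions, and define
\[
\mathfrak V_{n,k}(q,t)=\mathcal A_k(q,t)\big/\operatorname{span}\big\{\mathcal R_\lambda-\mathcal R_{(\lambda_2,\dots,\lambda_k,\lambda_1+n)}\big\}.
\]
This is a module over the ring of symmetric Laurent polynomials.

\begin{theorem}[structure of the blocks]\label{blocks}
Let Laurent polynomials in the $y_i$, symmetric within each class, act on $\cH_\sigma$ by their value at $\sigma$. For every block there is an isomorphism of modules
\[
\bigoplus_{\sigma\in\Omega}\cH_\sigma\cong\bigotimes_\rho\mathfrak V_{nd_\rho/r_\rho,\,k_\rho}(q^{r_\rho},t^{r_\rho}).
\]
\end{theorem}

Formally let $q\to\infty$ with $t$ fixed, so that $\bar t\to0$. Up to a common symmetric factor, $\mathcal R_\lambda$ becomes the Hall--Littlewood function $R_{(\lambda_k,\dots,\lambda_1)}$. The relations of $\mathfrak V_{n,k}$ become the affine straightening rule of \cite[Section 7]{Korff}, and \eqref{bae2} with $d=1$ becomes \eqref{qboson}. This is the sense in which $\mathfrak V_{n,k}(q,t)$ deforms the Verlinde algebra.

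\subsection{Orbital integrals and shuffle algebras}

We first study the system on $\mathbb G_m$, whose wave packets are mirabolic orbital integrals (compare \cite{Cheng}). When the slopes of two groups of particles are far apart, asymptotics in the style of \cite{Cas,SV} give a shuffle product. The distance required grows with the ramification, so this does not suffice on a curve of fixed modulus. The central step is Theorem \ref{exact}: the asymptotic formula is exact as soon as the slopes differ.

Several ideas are borrowed. Shuffle algebras built from Rankin--Selberg $L$-functions occur in \cite{KSV}, and the elliptic Hall algebra is related to ordinary orbital integrals in \cite{KT}. The description of slopes by degree conditions, and the filtration in Lemma \ref{gordon}, follow \cite{BS,FHHSY,Neg}. Bethe ansatz equations are derived from a quotient of a shuffle algebra in \cite{FJMM}. Baxter operators whose eigenvalues are local factors go back to \cite{GLO}, and the real analogue of Proposition \ref{baxter} is in \cite{Hal}.

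\subsection{Outline of the article}
\begin{description}
\item[\em Section 2.] We collect the results on $p$-adic groups that we use.
\item[\em Section 3.] We introduce the orbital integrals and compute their scattering matrix.
\item[\em Section 4.] We prove that the Bethe ansatz is exact and count the states of each slope.
\item[\em Section 5.] We impose periodic boundary conditions and obtain an action of the Bernstein centre on $\cH_N$.
\item[\em Section 6.] We express the transfer matrices through this action and prove Theorems \ref{main} and \ref{blocks}.
\item[\em Section 7.] We compare with the $q$-boson chain and state what remains open.
\end{description}

\section{Preliminaries}

Let $G=G_N=GL_N(F)$ act on the space $V=F^N$ of row vectors, with Haar measure $dg=|\det g|^{-N}d^+g$. We write $\cS(\cdot)$ for locally constant compactly supported functions and $e_H$ for the probability Haar measure of a compact group $H$. For a parabolic subgroup $P=MU$, the Jacquet module is $\pi_U$, its normalised version is $r_P\pi$, and the opposite of $U$ is $\bar U$.

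\subsection{The Bernstein centre}

The local Langlands correspondence identifies parameters with cuspidal supports, preserves local factors, and identifies blocks with Bernstein components. The centre $\fZ_\Omega$ of a block is the ring of Laurent polynomials in the $y_i$ that are symmetric within each class. It carries the involution $z^*(y)=\overline{z(1/\bar y)}$. We write $\fZ$ and $\fZ_M$ for the centres of $G$ and of a Levi subgroup $M$. On each block, $\fZ_M$ is finite over $\fZ$.

For a set $S$ of constituents put $\rk S=\sum_{i\in S}d_i$. Let $\deg_S$ be the degree of a rational function when $y_i$ has degree $r_i$ for $i\in S$ and degree $0$ otherwise.

A \emph{string type} of $\Omega$ is a choice of a partition of each $k_\rho$. It labels the family of representations $\delta_1\times\dots\times\delta_l$ in which a part $\mu_i$ corresponds to an essentially square-integrable $\delta_i$ with cuspidal support $u_i,q^ru_i,\dots,q^{r(\mu_i-1)}u_i$. The tempered representations are the members with all $\delta_i$ unitary, and they are determined by their cuspidal supports. On the open family, where all $\mu_i=1$, the Plancherel measure $d\mu$ is a constant multiple of
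\begin{equation}\label{density}
\prod_{i\ne j}\frac{1-z_{ij}}{1-q^{-r}z_{ij}}\,dy,\qquad z_{ij}=y_j/y_i
\end{equation}
\cite{Sha,Wal}. Such products always run over pairs in the same class. For $\alpha\in\mathbb Q$, let $p(\Omega,\alpha)$ be the number of string types in which every part satisfies $\alpha\mu_id\in r\mathbb Z$.

\subsection{Rankin--Selberg integrals}

In this subsection $t=q^{-s}$ is a variable. Let $\pi$ be irreducible and generic, and let $\mathrm N$ be the upper unitriangular group. Normalise the Whittaker functions of $\pi$ and $\pi^\vee$ so that $W_w(1)W_{w'}(1)$ is the stable integral of $\langle\pi(u)w,w'\rangle\psi^{-1}(u)$ over $\mathrm N$ \cite[Section 2]{LM}. For $\f\in\cS(G)$ and $\phi\in\cS(V)$ define
\[
\langle\beta_\pi(\phi)w,w'\rangle=\int_{\mathrm N\backslash G}W_w(h)W_{w'}(h)\phi(e_Nh)|\det h|^s\,dh,\qquad
J_\pi(\f\otimes\phi)=\tr\big(\beta_\pi(\phi)\pi(\f)\big).
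\]
The operator $\beta_\pi(\phi)$ commutes with every compact subgroup fixing $\phi$. We use three facts.

\begin{description}
\item[(R1)] For tempered $\pi$ the integral converges when $\operatorname{Re}s>0$, and $J_\pi\neq0$. The measure on $\mathrm N\backslash G$ can be chosen, independently of $\pi$, so that $\beta_\pi(\phi)=\int_V\phi$ at $s=1$ \cite{JPSS}, \cite[Section 4]{LM}.

\item[(R2)] On each family, $J_\pi(\Phi)/L(s,\pi\times\pi^\vee)$ is a Laurent polynomial in $t$ and the $u_i$. For a cuspidal block every Laurent polynomial arises in this way. If $\delta_i,\delta_j$ belong to the same class, then $L(s,\delta_i\times\delta_j^\vee)^{-1}$ is a polynomial of degree $\min(\mu_i,\mu_j)$ in $u_i/u_j$. Otherwise it is $1$.

For each individual $\pi$ this is in \cite{JPSS}. The stable integral stabilises on a subgroup depending only on the level \cite[Section 2]{LM}. Hence the coefficient of each power of $t$ is a Laurent polynomial in the $u_i$, and by Baire's theorem only finitely many powers occur.

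\item[(R3)] For tempered $\pi$ and $\operatorname{Re}s=\frac12$,
\[
\int_G\tr\big(\pi(h)\pi(\f)\pi(h)^{-1}\pi(\f')^*\big)\,\langle\phi(\cdot\,h),\phi'\rangle\,|\det h|^s\,dh=C_N\,J_\pi(\f\otimes\phi)\,\overline{J_\pi(\f'\otimes\phi')},
\]
where $C_N>0$ is independent of $\pi$. This is the split case of the local Ichino--Ikeda identity for Fourier--Jacobi periods \cite[Section 17]{BLX}.
\end{description}

On the double coset of $\varpi^\lambda$ we have $|\det h|^{1/2}|\langle\phi(\cdot\,h),\phi'\rangle|=O(q^{-\sum|\lambda_i|/2})$. With Harish-Chandra's function $\Xi$ it follows that
\begin{equation}\label{Xi}
\int_G\Xi(h)^2\,|\langle\phi(\cdot\,h),\phi'\rangle|\,|\det h|^{1/2}dh<\infty .
\end{equation}

\subsection{Types}

A \emph{norm} $\xi$ on $V$ is an ultrametric norm with nonzero values in $q^{\mathbb Q}$. Let $G_\xi$ be its isometry group, and write $U_\xi=U\cap G_\xi$. We call $g$ a \emph{similitude of slope} $\alpha$ if $\xi(vg)=q^{-\alpha}\xi(v)$ for all $v$.

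Let $L=\prod G_{d_i}$ be a Levi subgroup carrying the cuspidal supports in $\Omega$. Choose a maximal simple type \cite{BK} for each factor, and let $\varepsilon$ be the product of their idempotents. Call $\xi$ \emph{compatible} if it is a direct sum of norms whose balls form the lattice chains of these types. The summands may be rescaled independently.

\begin{description}
\item[(T1)] For every compatible $\xi$, every parabolic subgroup $LU$ and every smooth $\pi$, the projection $e_{U_\xi}e_{\bar U_\xi}\varepsilon\pi\to\varepsilon\pi_U$ is bijective. This follows from Dat's theorem that idempotents of semisimple characters are $P$-good \cite[Sections 3 and 7]{Dat}.

\item[(T2)] If $\Omega$ involves a single class, the type of $L$ has a $G$-cover $(\mathsf J,\lambda)$ whose Hecke algebra is the affine Hecke algebra of $\mathbb Z^k\rtimes\mathfrak S_k$ with parameter $q^r$. The basis element $T_w$ is supported on $\mathsf Jw\mathsf J$, where $w$ is a block monomial matrix and each generator of $\mathbb Z^k$ has $\val\det=r$. The compatible norms are the rational points of an apartment for this group, and $\mathsf J$ fixes the closed fundamental alcove \cite[Sections 5.5, 5.6 and 7]{BK}, \cite{BK2}.

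\item[(T3)] Choose an element $w$ of minimal length in each conjugacy class. The $T_w$ are linearly independent in the cocentre. If $w$ has finite order modulo the centre, then it fixes a point of the closed alcove modulo the diagonal direction \cite{HN}. Tempered traces separate the elements of the cocentre \cite{Kaz}.
\end{description}

Let $p_\xi\in\cS(G_\xi)$ be the self-adjoint idempotent with image $e_{U_\xi}e_{\bar U_\xi}\varepsilon\pi$. It is a polynomial in $e_{U_\xi}e_{\bar U_\xi}e_{U_\xi}\varepsilon$. Suppose such data are given on each factor of a Levi subgroup $M$, and put $\xi=\bigoplus\xi_i$ and $p_M=\bigotimes p_{\xi_i}$. Applying (T1) in $M$ and in $G$, we find that for every parabolic subgroup $MU$
\begin{equation}\label{good}
e_{U_\xi}e_{\bar U_\xi}\,p_M\pi\longrightarrow p_M\pi_U\quad\text{is bijective.}
\end{equation}
We call $\f\in\cS(G)$ \emph{adapted of slope} $\alpha$ if, for some such data, $\f=p_\xi\f p_\xi$ and $\f$ is supported on similitudes of $\xi$ of slope $\alpha$. Such a function belongs to the block $\Omega$.

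\begin{lemma}\label{types}
There are $p(\Omega,\alpha)$ adapted functions of slope $\alpha$ in the block $\Omega$ whose tempered traces are linearly independent.
\end{lemma}

\begin{proof}
First let $\Omega$ involve one class. A conjugacy class of $\mathbb Z^k\rtimes\mathfrak S_k$ is given by cycle lengths $\mu_i$ and cycle sums $j_i$. There are $p(\Omega,\alpha)$ classes with $j_ir=\alpha\mu_id$ for all $i$. By (T2) and (T3), the corresponding $T_w$ give functions in $e_\lambda\cS(G)e_\lambda$ with independent traces. Each is supported on similitudes of slope $\alpha$ of a compatible norm $\xi$ with $\mathsf J\subset G_\xi$.

The Iwahori decomposition of the cover gives $p_\xi\pi\subset e_{U_\xi}e_\lambda\pi$. Both $p_\xi\pi$ and $e_\lambda\pi$ project bijectively onto $\varepsilon\pi_U$. Hence $e_{U_\xi}:e_\lambda\pi\to p_\xi\pi$ is bijective for all $\pi$, and so $p_\xi=ab$, $e_\lambda=ba$ for some $a,b\in\cS(G_\xi)$. Replacing $\f$ by $a\f b$ makes it adapted and does not change its traces.

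In general, let $M$ be the Levi subgroup with one factor for each class, and let $\f_M$ be a product of adapted functions of slope $\alpha$. Its support normalises $U_\xi$ and $\bar U_\xi$. So $\f_M$ commutes with the projection $p_\xi$ onto the left side of \eqref{good}. Then $p_\xi\f_M$ is adapted, and its trace on $\pi$ is $\tr\pi_U(\f_M)$. The Jacquet functor gives an equivalence between $\Omega$ and the corresponding block of $M$, and the claim follows.
\end{proof}

\section{Mirabolic orbital integrals and the shuffle product}

\subsection{The Plancherel formula}

For $(g,v)\in G\times V$ put
\[
\delta(g,v)=\det(v,vg,\dots,vg^{N-1}),\qquad \delta^\natural=|\delta|\,|\disc g|^{-1/2},\qquad \Delta(D)=|\disc D|\,|\det D|^{1-N}.
\]
For $\Phi\in\cS(G\times V)$ define a function $O_\Phi$ on $\mathcal D_N$ by pushing forward along the characteristic polynomial:
\begin{equation}\label{O}
O_\Phi\,\Delta^{1/2}d^\times D=\operatorname{char}_*\big(\Phi\cdot(\delta^\natural)^{s-1}dg\,dv\big).
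\end{equation}
A pair with $\delta\ne0$ is uniquely of the form $(h^{-1}C_Dh,eh)$, where $C_D$ is the companion matrix and $e$ its standard cyclic vector. In these coordinates $d^+g\,dv=|\det h|\,dh\,dD$. Hence
\begin{equation}\label{O2}
O_\Phi(D)=|\det D|^{(1-N)/2}|\disc D|^{(1-s)/2}\int_G\Phi(h^{-1}C_Dh,eh)|\det h|^sdh .
\end{equation}
Let $\cF_N$ be the space of these functions, and let $\cF=\bigoplus_{N\ge0}\cF_N$ with $\cF_0=\mathbb C$. By \eqref{O2}, $\cF_N$ contains $|\disc|^{(1-s)/2}$ times any test function on the monic polynomials with $\det D\ne0$.

\begin{proposition}[Plancherel formula]\label{planch}
The space $\cF_N$ is dense in $L^2(\mathcal D_N)$, and
\[
\langle O_\Phi,O_{\Phi'}\rangle=C_N\int J_\pi(\Phi)\overline{J_\pi(\Phi')}\,d\mu(\pi).
\]
\end{proposition}

\begin{proof}
For $\Phi=\f\otimes\phi$ and $\Phi'=\f'\otimes\phi'$, formula \eqref{O2} gives
\begin{equation}\label{inner}
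\langle O_\Phi,O_{\Phi'}\rangle=\int_G\langle\f(h^{-1}\cdot h),\f'\rangle\,\langle\phi(\cdot\,h),\phi'\rangle\,|\det h|^sdh .
\end{equation}
Insert Harish-Chandra's Plancherel formula for the first factor. The resulting traces are $O(\Xi(h)^2)$ uniformly in $\pi$, so the integrals converge absolutely by \eqref{Xi}. Now apply (R3). Density follows from the remark after \eqref{O2}.
\end{proof}

Consequently $J_\pi(\Phi)$ depends only on $O_\Phi$. The centre acts on $\cF_N$, with $z^*$ adjoint to $z$, and $\cF_N$ is the orthogonal sum of its block components $\cF_\Omega$.

By (R2), $J(f)$ is a rational function on $\Omega$ with denominator $\prod_{i\ne j}(1-t^rz_{ij})$. This denominator does not vanish identically on any family, because $|t|=q^{-1/2}$. So $f\mapsto J(f)$ identifies $\cF_\Omega$ with a nonzero fractional ideal of $\fZ_\Omega$.

\subsection{Separated slopes}

For $M=G_{N_1}\times\dots\times G_{N_l}$ put $\cF_M=\bigotimes\cF_{N_i}$. Call $(D_1,\dots,D_l)$ \emph{ordered} if all slopes of $D_i$ are smaller than those of $D_{i+1}$. Call $X\in\cF_M$ ordered if it is supported on ordered tuples. For such $X$ define
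\[
[X](D_1\cdots D_l)=X(D_1,\dots,D_l),
\]
and extend by zero. The Jacobian of multiplication of polynomials is the resultant, so $X\mapsto[X]$ is an isometry. Let $P=MU$ be the parabolic subgroup whose radical is contracted by conjugation with ordered elements of $M$.

\begin{lemma}[descent]\label{descent}
The map $X\mapsto[X]$ identifies the ordered elements of $\cF_M$ with the elements of $\cF_N$ supported on products of ordered tuples.

More precisely, let $\xi=\bigoplus\xi_i$ be a norm and let $\K=\{h:\|h-1\|_\xi\le q^{-b}\}$ with $b>0$. Suppose that $\K$ fixes $\phi$ and that $\f_M$ is bi-invariant under $\K\cap M$. Suppose also that, for $m\in\operatorname{supp}\f_M$, the maps $\operatorname{Ad}m$ on $\operatorname{Lie}U$ and $\operatorname{Ad}m^{-1}$ on $\operatorname{Lie}\bar U$ are strict contractions. Then
\[
[O_{\f_M\otimes\phi}]=O_{\f\otimes\phi},\qquad \f=e_\K\,(\delta_P^{-1/2}\f_M)\,e_\K .
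\]
\end{lemma}

\begin{proof}
On the set $M^+$ of ordered elements we have $\delta^\natural=\prod\delta_i^\natural$ and $\Delta=\delta_P^{-1}\prod\Delta_i$. By \eqref{O}, the formula holds when $\f$ is the average of the $\K$-conjugates of the measure $\delta_P^{-1/2}\f_M\,dm$.

Generalised eigenspaces are canonical, so the union of the conjugates of $M^+$ is the open set $G\times_MM^+$. Every test function on $(G\times_MM^+)\times V$ is a sum of conjugates of functions of the above kind. This proves the first statement. Under the contraction hypothesis the average equals $e_\K(\delta_P^{-1/2}\f_M)e_\K$, by the lemma of Deligne and Casselman \cite[Section 5]{Cas}.
\end{proof}

\subsection{The scattering matrix}

Set $c(\sigma_i,\sigma_j)=1$ for constituents in different classes. In a common class, let $c(\sigma_i,\sigma_j)$ be the function $c(y_i,y_j)$ of \eqref{c} with $(q,t)$ replaced by $(q^r,t^r)$. The \emph{shuffle product} of a rational function $R$ on the parameters of $M$ is
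\begin{equation}\label{shuffle}
(*R)(\sigma)=\sum_{S_1\sqcup\dots\sqcup S_l}R(\sigma_{S_1},\dots,\sigma_{S_l})\prod_{a<b}\ \prod_{i\in S_a,\,j\in S_b}c(\sigma_i,\sigma_j),
\end{equation}
where $\rk S_a=N_a$. Let $\zeta\in\fZ_M$ be translation by the central element $(1,\varpi,\dots,\varpi^{l-1})$.

\begin{proposition}[asymptotic Bethe ansatz]\label{asymp}
There are integers $m_\Omega$ such that, with $\hat f=(qt)^{-m_\Omega}J(f)$ on the block $\Omega$, we have
\[
\widehat{[\zeta^jX]}=*(\zeta^j\hat X)\qquad\text{for every }X\in\cF_M\text{ and all large }j .
\]
\end{proposition}

\begin{proof}
\emph{The form of the answer.} Let $X=O_{\f_M\otimes\phi}$ and fix a small $\K$. For large $j$, Lemma \ref{descent} applies to $\zeta^j\f_M$ and gives a function $\f_j$. Raising $j$ by one multiplies $\pi(\f_j)$ by $\delta_P(\zeta)^{-1/2}e_\K\pi(\zeta)e_\K$. By Jacquet's lemma, the summand of $\pi^\K$ on which this operator is invertible is $(r_P\pi)^{\K\cap M}$. The operator is nilpotent on the complementary summand, and $\dim\pi^\K$ is bounded. So for large $j$ and all $\pi$,
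\begin{equation}\label{cass}
J_\pi[\zeta^jX]=\tr\big(\beta'\,r_P\pi(\zeta^j\f_M)\big),
\end{equation}
where $\beta'$ is the compression of $\beta_\pi(\phi)$.

The right side is an exponential polynomial in $j$. Its value at $j=0$ is therefore a linear form in $X$, and it is killed by the annihilator of $r_P\pi$ in $\fZ_M$. For $\pi$ in general position, $r_P\pi$ is a sum of irreducibles $\pi_M$ with distinct cuspidal supports, at each of which $\cF_M$ is locally free of rank one. The form thus equals $\sum c_M(\pi_M)J_{\pi_M}(X)$ for some coefficients $c_M$.

Using \eqref{cass} in stages gives $c_L=c_M\prod_ic_{L\cap G_{N_i}}$ for $L\subset M$. It therefore suffices to prove, for each ordering of the cuspidal Levi subgroup $L$ of $\Omega$, that
\begin{equation}\label{cL}
c_L=(qt)^{m_\Omega}\prod_{i<j}c(\sigma_i,\sigma_j).
\end{equation}

\emph{Poles.} By (R2), $J(X)/\prod_iL(s,\sigma_i\times\sigma_i^\vee)$ can be any Laurent polynomial. Let it run through a basis over $\fZ_\Omega$ and solve the resulting linear system for $c_L$. The dual basis for the trace form has the Vandermonde determinant as denominator. Hence
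\[
c_L=\frac{A(y,t)}{\prod_{i\ne j}(1-t^rz_{ij})\prod_{i<j}(1-z_{ji})}
\]
with $A$ a Laurent polynomial in $y$ and $t$. At $t=1/q$ the operator $\beta'$ is the scalar $\int\phi$ by (R1), and so $c_L=1$ there.

\emph{Modulus.} Take $z\in\fZ_\Omega$ that cancels the poles and vanishes on all families but the open one. Apply Proposition \ref{planch} to the identity $\|[\zeta^jzX]\|=\|zX\|$ and let $j\to\infty$. The cross terms disappear by the Riemann--Lebesgue lemma. Since $X$ is arbitrary, $|c_L|^2$ times the density \eqref{density} is a constant depending only on $\Omega$. So on the torus $|y_i|=1$, $|t|=q^{-1/2}$,
\[
A\bar A=C_\Omega\prod_{i\ne j}(1-t^rz_{ij})(1-\bar t^{\,r}z_{ji})(1-q^{-r}z_{ij}).
\]
The factors are distinct irreducible Laurent polynomials in $(y,t)$, and conjugation matches them in pairs. Hence $A$ is a unit times one factor from each pair.

\emph{Choice of factors.} Let $\pi$ be tempered, with one string of length two and otherwise in general position. By Casselman's criterion, \eqref{cass} grows at most polynomially in $j$. An ordering of the cuspidal support with $z_{ij}=q^r$ for some $i<j$ would contribute a growing exponential. So $A$ contains $1-q^{-r}z_{ij}$ for $i<j$.

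The condition $c_L=1$ at $t=1/q$ now forces the other two factors to be $1-t^rz_{ji}$ and $1-\bar t^{\,r}z_{ji}$. It also forces the unit to be a power of $qt$. The modulus of this power is $C_\Omega^{1/2}$, so the exponent does not depend on the ordering. This proves \eqref{cL}.
\end{proof}

On each block, $\zeta^{-1}$ is integral over $\fZ$. Hence every $X\in\cF_M$ is a $\fZ$-linear combination of the $\zeta^jX$ with $j$ large. Since \eqref{shuffle} is $\fZ$-linear, $*\hat X$ is the transform of an element $*X\in\cF_N$. In this way $(\cF,*)$ becomes an associative algebra.

\section{Exactness of the Bethe ansatz}

For an interval $I$, let $\cF_I\subset\cF$ consist of the functions supported on polynomials with all slopes in $I$. Let $\Pi_I$ be the orthogonal projection onto it. We write $\cF_\alpha$, $\cF_{\le\alpha}$ and so on in the obvious way. A \emph{stratum} is the set of polynomials with a given multiset of slopes.

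\begin{theorem}[exactness]\label{exact}
\begin{enumerate}
\item[(a)] $*X=[X]$ for every ordered $X$.
\item[(b)] If $f\in\cF_{\le\alpha}$, then $\langle f,a*b\rangle=\langle f,a*\Pi_{\le\alpha}b\rangle$ for all $a,b$. If $f\in\cF_{\ge\alpha}$, then $\langle f,a*b\rangle=\langle f,\Pi_{\ge\alpha}a*b\rangle$.
\item[(c)] $f\in\cF_{\le\alpha}$ if and only if $\deg_S\hat f\le\alpha\rk S$ for every block and every nonempty $S$. Likewise, $f\in\cF_{\ge\alpha}$ if and only if $\deg_S\hat f(y^{-1})\le-\alpha\rk S$ for every block and every nonempty $S$.
\end{enumerate}
\end{theorem}

The function $c(y,y')$ has finite nonzero limits as $y/y'\to0,\infty$. So (c) implies that each $\cF_I$ is a subalgebra and is the sum of its block components $\cF_{I,\Omega}$. The slopes in a given rank form a discrete set, so strict inequalities are covered as well. We need two lemmas.

\begin{lemma}\label{adapted}
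Let $\f_1,\dots,\f_l$ be adapted to norms $\xi_1,\dots,\xi_l$, with slopes $\alpha_1<\dots<\alpha_l$. Let $\f_M=\bigotimes\f_i$, and let $\phi$ be the indicator function of the unit ball of $\xi=\bigoplus\xi_i$. Then $X=O_{\f_M\otimes\phi}$ satisfies $*X=[X]$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{descent} with $b$ large. For $0\le a\le b$ put $U_a=\{u\in U:\|u-1\|_\xi\le q^{-a}\}$, and define $\bar U_a$ similarly. Then $J_\pi[X]$ is the trace of $\beta\mathsf T$ on $W=p_M\pi^\K$, where
\[
\beta=\beta_\pi(\phi),\qquad \mathsf T=e_{U_b}\,\pi(\delta_P^{-1/2}\f_M).
\]
Consider the subspaces
\[
W_a=e_{U_b}e_{\bar U_a}p_M\pi,\qquad W^a=W\cap\ker e_{U_a},
\]
for which $W_b=W$ and $W^b=0$. Since $G_\xi$ fixes $\phi$, the operator $\beta$ preserves all of them.

Let $\eta>0$ be the smallest gap between the $\alpha_i$. For $m\in\operatorname{supp}\f_M$ we have $mU_am^{-1}\subset U_{a+\eta}$ and $m\bar U_am^{-1}\supset\bar U_{a-\eta}$. Therefore
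\[
\mathsf TW_a\subset W_{\max(a-\eta,0)},\qquad \mathsf TW^a\subset W^{\min(a+\eta,b)}.
\]
So $\beta\mathsf T$ is nilpotent on $W/W_0$ and on $W^0$. Its trace is thus its trace on
\[
W_0/(W_0\cap W^0)\cong e_{U_\xi}e_{\bar U_\xi}p_M\pi\cong p_M\pi_U,
\]
where we used \eqref{good}. On this space $\mathsf T$ acts as $r_P\pi(\f_M)$.

The same argument applies to $\zeta^j\f_M$ for every $j\ge0$. Hence $J_\pi[\zeta^jX]$ is an exponential polynomial in $j$ for all $j\ge0$. For $\pi$ in general position so is $J_\pi(*\zeta^jX)$. The two agree for large $j$ by Proposition \ref{asymp}, and therefore at $j=0$.
\end{proof}

\begin{lemma}\label{gordon}
The elements of $\cF_\Omega$ that satisfy both degree conditions in (c) for the same $\alpha$ form a space of dimension at most $p(\Omega,\alpha)$.
\end{lemma}

\begin{proof}
Order the string types totally, refining the dominance order. Suppose that $\hat f$ vanishes on all families larger than $\mu$, and restrict it to the family $\mu$.

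Two strings in the same class are linked for exactly $2\min(\mu_i,\mu_j)$ values of $u_i/u_j$. At these values the cuspidal support also belongs to a larger family, obtained by taking the union and the intersection of the two strings. So $\hat f$ vanishes there. By (R2), the denominator has the same number $2\min(\mu_i,\mu_j)$ of linear factors in $u_i/u_j$. They do not vanish at the linked values, since $|t|=q^{-1/2}$.

The restriction is therefore a Laurent polynomial times a fixed function with finite nonzero limits as $u_i\to0,\infty$. The degree conditions force the Laurent polynomial to be a multiple of $\prod_iu_i^{\alpha\mu_id/r}$. So each string type contributes at most one dimension, and only those counted by $p(\Omega,\alpha)$ contribute.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
We argue by induction on the rank $N$, for all $t$ with $|t|=q^{-1/2}$ at once. The two halves of (b) and of (c) are mirror images, so we prove the first halves.

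\smallskip
(a) Let $\Omega$ have rank less than $N$. Take the functions of Lemma \ref{types}, each tensored with the indicator function of the unit ball of its norm. By (R1) their transforms $J$ are linearly independent at $t=1/q$. They are rational in $t$, so they remain independent for all but finitely many $t$. By (c) in lower rank and Lemma \ref{gordon}, their orbital integrals then span $\cF_{\alpha,\Omega}$.

By associativity and induction it suffices to treat $X\in\cF_{\alpha_1}\otimes\dots\otimes\cF_{\alpha_l}$ with $\alpha_1<\dots<\alpha_l$. Lemma \ref{adapted} proves (a) for $t$ outside a countable set. The test functions in Lemma \ref{descent} do not depend on $t$, so both sides of $\widehat{[X]}=*\hat X$ are continuous in $t$. This gives (a) for all $t$.

\smallskip
(b) By (a), it suffices to show that $\langle f,a*b\rangle=0$ when $b\in\cF_\nu$ has positive rank and $\nu>\alpha$. Suppose not, and fix an upper bound $B$ for the slopes of $a$ and $b$. Among all counterexamples with this bound choose one with $\nu$ maximal, and then with the rank of $b$ maximal.

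We may assume that $a$ is supported on one stratum. If all slopes of $a$ are below $\nu$, then $a*b$ is orthogonal to $f$ by (a). So $a=a'*a''$, where $a''$ has positive rank and a single slope $\ge\nu$. The product respects the grading by $\val\det$, so $a''*b$ has mean slope $\ge\nu$. In particular $a'$ has positive rank, as otherwise $\langle f,a*b\rangle=0$.

Decompose $a''*b=\sum u*w$ into ordered products, with $w$ carrying the top slope. Each $w$ has slope greater than $\nu$, or slope $\nu$ and larger rank than $b$. By (c) in lower rank, the slopes of $w$ and of $a'*u$ are still at most $B$. This contradicts maximality.

\smallskip
(c) When $S$ consists of all constituents, the bound expresses the grading by $\val\det$. Otherwise $S$ and its complement determine a block of a two-factor Levi subgroup $M$, with $S$ in the second factor. Grade this block of $\cF_M$ by $\val\det$ of the second factor. We claim:
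\begin{equation}\label{claim}
\text{if }f_\Omega\neq0,\text{ then }\langle f,*Y\rangle\ne0\text{ for some homogeneous }Y\text{ of degree}\ \ge\deg_S\hat f .
\end{equation}
Together with (b), this gives the required bound.

Take a homogeneous $X\ne0$ in this block. Replacing $X$ by $\zeta^jX$ with $j$ large, we may assume that a single term of \eqref{shuffle} dominates, so that $\deg_S(*\hat X)=\deg X$. Let $P,P'\in\fZ_\Omega$ be the numerators of $\hat f$ and $*\hat X$ over the common denominator. Then $P\cdot(*X)=P'f_\Omega$. For $j$ large, all homogeneous components of $PX$ are ordered. Let $Y_0\neq0$ be the one of top degree. Then
\[
\langle f,*(P'^*Y_0)\rangle=\langle P'f_\Omega,*Y_0\rangle=\langle[PX],[Y_0]\rangle=\|Y_0\|^2\ne0 .
\]
Every component of $P'^*Y_0$ has degree at least $\deg_SP+\deg X-\deg_SP'=\deg_S\hat f$. This proves \eqref{claim}.

Conversely, let $\nu$ be the largest slope occurring in the support of $f$, and let $N'$ be its largest multiplicity. Write $f$ as a sum of ordered products of elements with a single slope, and apply the bound just proved to each factor. If $\rk S=N'$, a term of \eqref{shuffle} has $\deg_S<\nu N'$ unless $S$ fills exactly a factor of slope $\nu$. The remaining terms add up to the transform of an element of $\cF_{<\nu}\otimes\cF_\nu$ times factors $c$. This element is nonzero for a suitable block and a suitable $S$. Hence $\deg_S\hat f=\nu\rk S$, and the degree conditions force $\nu\le\alpha$.
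\end{proof}

\begin{corollary}\label{structure}
\begin{enumerate}
\item[(i)] $\dim\cF_{\alpha,\Omega}=p(\Omega,\alpha)$.
\item[(ii)] The map $f\mapsto\hat f$ identifies $\cF_\Omega$ with $\bigotimes_\rho\mathcal A_{k_\rho}(q^{r_\rho},t^{r_\rho})$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) The upper bound is Lemma \ref{gordon}, and we have seen that equality holds for all but finitely many $t$. Let $t_0$ be one of the remaining values. The transforms of the adapted test functions are holomorphic in $t$, with values in $L^2(d\mu)$. As $t\to t_0$ their span converges to a space of dimension $p(\Omega,\alpha)$. By continuity this space is orthogonal to $J(\Phi)$ for every $\Phi$ supported off the stratum of slope $\alpha$.

By (R1) and the Stone--Weierstrass theorem, $J(\cF_\Omega)$ is dense in the $\Omega$-part of $L^2(d\mu)$. So the limit space lies in the closure of $J(\cF_{\alpha,\Omega})$, which is finite-dimensional and hence closed.

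(ii) For cuspidal $\Omega$ this is (R2). For other blocks, the span of products of elements of positive rank contains all functions supported on strata with more than one slope. Its orthogonal complement in each finite-dimensional space $\cF_{\alpha,\Omega}$ is zero by \eqref{claim}. So $\cF$ is generated by its cuspidal blocks, and (ii) follows from \eqref{shuffle}.
\end{proof}

\section{Periodic boundary conditions}

Let $\tau$ also denote the automorphism of $\cF$ induced by multiplying all roots by $\tau$. It is unitary, shifts slopes by $n$, and multiplies $\hat f$ by $\det\sigma(\tau)$. From now on $I=[0,n)$, so that $\cF_I$ is dense in $\bigoplus_N\cH_N$. Put
\[
\cN=\operatorname{span}\{a*f-f*\tau a:\ a,f\in\cF\}.
\]
This is a submodule for the Bernstein centre. The quotient $\cF/\cN$ is the twisted cocentre of $\cF$.

\begin{proposition}[straightening]\label{straight}
$\cF=\cF_I\oplus\cN$.
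\end{proposition}

\begin{proof}
Let $\cN_-$ and $\cN_+$ be spanned by the relations with $a\in\cF_{<0}$ and $a\in\cF_{\ge0}$ respectively. Multiplication identifies $\cF_{<0}\otimes\cF_{\ge0}$ with $\cF$, so $\cN=\cN_-+\cN_+$.

\emph{Step 1: $\cF=\cF_{\ge0}\oplus\cN_-$.} Define a linear map by $a*b\mapsto b*\tau a$ for $a\in\cF_{<0}$ and $b\in\cF_{\ge0}$. It sends $\cF_{\ge\alpha}$ into $\cF_{\ge\min(0,\alpha+n)}$. Its powers therefore stabilise to a projection $R$ onto $\cF_{\ge0}$, which is the identity modulo $\cN_-$. We must show that $R(a*f)=R(f*\tau a)$ for $a\in\cF_{<0}$.

This holds by definition when $f\in\cF_{\ge0}$. If $f=a'*b$ with $a'\in\cF_{<0}$ and $b\in\cF_{\ge0}$, it reads
\[
R\big((b*\tau a)*\tau a'\big)=R\big(a'*(b*\tau a)\big).
\]
This is the same statement for the pair $(a',b*\tau a)$. Lower bounds $(\alpha,\alpha')$ for the slopes of the pair have been replaced by $(\alpha',\min(0,\alpha+n))$. After finitely many steps we reach the known case.

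\emph{Step 2: modulo $\cN_-$, the space $\cN_+$ is spanned by the relations with $a,f\in\cF_{\ge0}$.} Let $a\in\cF_{\ge0}$ and $f=a'*b$ as above. Write $a*a'=\sum a_-*a_+$ with $a_-\in\cF_{<0}$ and $a_+\in\cF_{\ge0}$. Modulo $\cN_-$,
\[
a*f-f*\tau a\equiv\sum\big(a_+*(b*\tau a_-)-(b*\tau a_-)*\tau a_+\big).
\]
If $f\in\cF_{\ge\alpha}$ with $\alpha<0$, then $b*\tau a_-\in\cF_{\ge\min(0,\alpha+n)}$. Iterating proves the claim.

\emph{Step 3.} Inside $\cF_{\ge0}=\cF_I\otimes\tau\cF_{\ge0}$ use the map $b*\tau a\mapsto a*b$. The mirror image of Step 1 shows that $\cF_I$ is a complement to the span of the relations with $a,f\in\cF_{\ge0}$.
\end{proof}

Let $\red:\cF\to\cF_I$ be the projection along $\cN$. The Bernstein centre acts on $\cF_I$ by $z\circ f=\red(zf)$.

\begin{proposition}[unitarity]\label{star}
For $f,f'\in\cF_{I,\Omega}$ we have $\langle z\circ f,f'\rangle=\langle f,z^*\circ f'\rangle$.
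\end{proposition}

\begin{proof}
Fix a class $\rho$ and $u\in\mathbb R$. On every block put $Z=\prod_{\sigma_i\in\rho}(1+uy_i)$. These elements and their adjoints generate $\fZ_\Omega$, so it suffices to treat $Z$. Both $Z$ and $Z^*$ are algebra endomorphisms of $\cF$ commuting with $\tau$. Since $r\le d$, Theorem \ref{exact}(c) gives
\[
Z\cF_I\subset\cF_{[0,2n)},\qquad Z^*\cF_I\subset\cF_{[-n,n)}.
\]
Let $a,b,a',b'$ run through an orthonormal basis of $\cF_I$ compatible with the blocks. Then
\[
Z\circ f=\sum\langle Zf,b*\tau a\rangle\,a*b=\sum\langle f,Z^*b*Z^*\tau a\rangle\,a*b .
\]
Here $Z^*b\in\cF_{<n}$ and $Z^*\tau a\in\cF_{\ge0}$. By Theorem \ref{exact}(b) we may project both onto $\cF_I$. This gives
\[
\langle Z\circ f,f'\rangle=\sum\langle f,b'*a'\rangle\,\langle b',Z^*b\rangle\,\langle a',Z^*\tau a\rangle\,\langle a*b,f'\rangle .
\]
Similarly $Z^*\circ f'=\sum\langle f',Z\tau^{-1}a'*Zb'\rangle\,b'*a'$, and the same argument gives
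\[
\langle f,Z^*\circ f'\rangle=\sum\langle f,b'*a'\rangle\,\langle Zb',b\rangle\,\langle Z\tau^{-1}a',a\rangle\,\langle a*b,f'\rangle .
\]
The two sums agree term by term.
\end{proof}

Each $\cF_{I,\Omega}$ is finite-dimensional, and $\fZ_\Omega$ acts on it by commuting normal operators. We define $\cH_\sigma$ to be the joint eigenspace on which the centre acts by evaluation at $\sigma$. Then $\cH_N=\widehat\bigoplus_\sigma\cH_\sigma$.

\section{The transfer matrices}

\subsection{The Baxter operator on the multiplicative group}

Let $K_0(D',D)$ be given by \eqref{kernel} with $\vartheta(x)$ replaced by $|1-x|\,|x|^{-1/2}$. It makes sense for polynomials of any two degrees. Let $\Q(\chi)$ be the operator on functions on $\mathcal D_N$ with kernel $K_0(D',D)\chi(\det D'/\det D)$.

\begin{proposition}\label{baxter}
For unitary $\chi$, the operator $\Q(\chi)$ is bounded on $L^2(\mathcal D_N)$, and so is the operator with kernel $|K_0|$. Under $f\mapsto J(f)$ the operator $\Q(\chi)$ becomes multiplication by
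\[
Q_\pi(\chi)=\gamma\big(\tfrac{1+s}2,\pi\otimes\chi\big)\big/\gamma\big(\tfrac{1-s}2,\pi\otimes\chi\big).
\]
\end{proposition}

\begin{proof}
Let $\hat\phi$ be the Fourier transform of $\phi$, a function of column vectors $w$. Identify $V$ with the \'etale algebra $F[g]$ by a cyclic vector $v_0$, and choose $w_0$ with $v_0aw_0=\tr a$ for $a\in F[g]$. Then $\delta(g,v_0)\delta(g,w_0)=\disc g$. Tate's functional equation therefore shows that $\gamma_DO_{\f\otimes\phi}$ is the orbital integral of $\f\otimes\hat\phi$ formed with $1-s$ in place of $s$.

Put
\[
\f_1=\f\,\chi^{-1}(\det)|\det|^{(N-s)/2},\qquad \f_2=\bar\f'\,\chi(\det)|\det|^{(N-s)/2}.
\]
When we insert \eqref{O}, the discriminants cancel, and
\[
\langle\Q(\chi)O_{\f\otimes\phi},O_{\f'\otimes\phi'}\rangle=
\int\f_1(g)\f_2(g')\hat\phi(w)\bar\phi'(v)\,\frac{|\delta(g,w)\delta(g',v)|^{-s}}{|\Res(g,g')|^{1-s}}\,dg\,dg'\,dv\,dw .
\]
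The linear map $B\mapsto gB-Bg'$ has determinant $\pm\Res(g,g')$. By Cauchy's determinant formula, the solution of $gB-Bg'=wv$ has $\det B=\pm\delta(g,w)\delta(g',v)/\Res(g,g')$. So the fraction is the integral over $B$ of $|\det B|^{-s}$ against the Dirac measure of this equation.

Represent the Dirac measure by a Fourier integral over a matrix $h$, and substitute $Y=hB$. With
\[
F_1(Y)=\int\f_1(g)\psi(\tr gY)\,dg,\qquad F_2(Y)=\int\f_2(g)\psi(-\tr gY)\,dg,
\]
we obtain
\begin{equation}\label{form}
\int_G\langle\phi(\cdot\,h),\phi'\rangle|\det h|^s\int F_1(h^{-1}Yh)F_2(Y)\,|\det Y|^{-s}d^+Y\,dh .
\end{equation}
The functions $|\det Y|^{(N-s)/2}F_i(Y)$ lie in the Harish-Chandra Schwartz space of $G$, because $\operatorname{Re}s<1$. The inner integral, taken with absolute values, is thus $O(\Xi(h)^2)$, and \eqref{form} converges absolutely by \eqref{Xi}.

For fixed invertible $B$, the Fourier inversion above involves only test functions. The other changes of order are justified by Tonelli's theorem when $s=\frac12$, $\chi=1$ and $\f,\f',\hat\phi,\phi'\ge0$. That case dominates the general one.

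Now apply the Plancherel formula to the inner integral of \eqref{form}, and use the Godement--Jacquet functional equation \cite{GJ} for $F_1$ and $F_2$. Compared with \eqref{inner}, the trace on $\pi$ is multiplied by
\[
\gamma(\tfrac{1-s}2,\pi^\vee\otimes\chi^{-1},\bar\psi)^{-1}\gamma(\tfrac{1-s}2,\pi\otimes\chi,\psi)^{-1}=Q_\pi(\chi).
\]
We conclude with (R3). The multiplier is bounded on the tempered dual, and $|K_0|$ is the kernel for $s=\frac12$, $\chi=1$. This gives the boundedness statements.
\end{proof}

\subsection{The monodromy matrix}

Put $\chi_m=\chi\,|\cdot|^{m(1-s)}$ and $\kappa_m=\chi(\tau)^m|\tau|^{(1-s)m^2/2}$. Let $D,D'$ have slopes in $I$, and let $x=\det D'/\det D$. The Gaussian factors in \eqref{kernel} combine to give $K=K_0\,q^{(1-s)(\val x)^2/2n}$. Hence
\begin{equation}\label{TQ}
\T(\chi)=\sum_{m\in\mathbb Z}\kappa_m\,\Pi_I\,\Q(\chi_m)\,\Pi_I .
\end{equation}
Since $\val x$ is bounded, $\T(\chi)$ is a bounded operator. The next proposition says that the truncation $\Pi_I$ in \eqref{TQ} can be replaced by straightening.

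\begin{proposition}\label{transfer}
Let $f\in\cF_{I,\Omega}$. For all $\chi$ outside a countable set,
\[
\T(\chi)f=\sum_m\kappa_m\,Q(\chi_m)\circ f,
\]
where $Q(\chi_m)$ is the rational function $\sigma\mapsto Q_\sigma(\chi_m)$.
\end{proposition}

\begin{proof}
\emph{Factorisation.} For $i,j\in\mathbb Z$, let $\T_{ij}$ be the operator with kernel
\[
K_0(D',D)\,\chi_{(i+j)/2}(\det D'/\det D),\qquad \deg D'-\deg D=i-j .
\]
In particular $\T_{mm}=\Q(\chi_m)$. Suppose that all slopes of $D_1,D_1'$ are below those of $D_2,D'_2$. Since $|1-x|\,|x|^{-1/2}=|x|^{1/2}$ for $|x|>1$, we have
\begin{equation}\label{mono}
\T_{il}(D_1'D_2',D_1D_2)=\T_{ij}(D_1',D_1)\,\T_{jl}(D_2',D_2),
\end{equation}
where $j$ is fixed by the degrees.

For $j\ge i$ let $u_{ji}(D)=\T_{ji}(D,1)=\Delta(D)^{(1-s)/2}\chi_{(i+j)/2}(\det D)$. Let $u^-_{ji}$ and $u^+_{ji}$ be its restrictions to slopes $<0$ and $\ge0$. Its restriction to slopes $\ge n$ is $(\kappa_j/\kappa_i)\,\tau u^+_{ji}$. By \eqref{O2}, the restriction of $u_{ji}$ to any stratum lies in $\cF$. Now \eqref{mono} and Theorem \ref{exact}(a) give, stratum by stratum,
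\begin{equation}\label{three}
\kappa_m\Q(\chi_m)f=\sum_{i\le m\le j}\kappa_j\;u^-_{mi}*(\Pi_I\T_{ij}f)*\tau u^+_{jm}.
\end{equation}
Only terms with $j-i\le N$ occur.

The middle factors lie in $\cF$. Indeed, for unitary $\chi$ the function $\Q(\chi)f$ lies in the closure of $\cF_\Omega$, whose part on each stratum is finite-dimensional. Twisting $\chi$ by an unramified character only rescales the contribution of each pair of strata.

\emph{Summing over strata.} Fix the restriction of $\chi$ to $\mathcal O^\times$, and treat $\mathsf z=\chi(\varpi)$ as a variable. Form $\cF'$ from $\cF[\mathsf z^{\pm1}]$ by inverting, in each block, those elements of $\fZ_\Omega[\mathsf z^{\pm1}]$ that do not vanish identically in $\mathsf z$ at any point of $\Omega$. Taking norms from $\fZ_M$ to $\fZ$ shows that $\cF'$ is an algebra. The inverted elements act invertibly on $\cF_{I,\Omega}\otimes\mathbb C(\mathsf z)$. So $\red$ extends to $\cF'$ and still satisfies $\red(a*b)=\red(b*\tau a)$.

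On a stratum with multiplicities $N_1,\dots,N_l$ we have $u_{ji}=*X$ with $X$ ordered. Raising the $a$th slope by one multiplies $X$ by $C_a\mathsf z^{N_a}\zeta_a$. Here $C_a\neq0$ is a constant, and $\zeta_a\in\fZ_M$ is translation by $\varpi$ in the $a$th factor. So $u^\pm_{ji}$ is a finite sum of multiple geometric series, and summing them defines an element of $\cF'$.

For $m=0$ and unitary $\chi$, the series in \eqref{three} converge at unitary parameters. Indeed, moving the $b$ outermost roots outwards by one step gives a ratio of modulus $q^{-b^2/4}$. By Proposition \ref{baxter}, \eqref{three} therefore holds in $\cF'$ with left side $\kappa_mQ(\chi_m)f$. This is true first for $m=0$, and then for all $m$ by substituting $\chi_m$ for $\chi$.

\emph{The inversion relation.} For $j>i$, the element $\sum_mu^-_{jm}*u^+_{mi}$ is the sum of $u_{ji}$ over all strata. For fixed multiplicities and fixed slopes modulo $\mathbb Z$, this is a sum over the lattice points of a polyhedron that contains the line $\mathbb R(1,\dots,1)$. The rational generating function of such a polyhedron is zero. Hence
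\[
\sum_mu^-_{jm}*u^+_{mi}=\delta_{ji}\qquad\text{in }\cF' .
\]
The matrices $u^-$ and $u^+$ are unitriangular, so a one-sided inverse is two-sided:
\begin{equation}\label{inv}
\sum_mu^+_{jm}*u^-_{mi}=\delta_{ji}.
\end{equation}

\emph{Conclusion.} Apply $\red$ to \eqref{three}, move the last factor to the front, and sum over $m$. For fixed $m-i$ and $j-m$, a term is $\kappa_j$ times a rational function of $\chi_m(\varpi)$ with values in $\cF_{I,\Omega}$. The series therefore converges absolutely when no pole is met. Using \eqref{inv} and \eqref{TQ},
\[
\sum_m\kappa_mQ(\chi_m)\circ f=\sum_{i\le j}\kappa_j\red\Big(\sum_mu^+_{jm}*u^-_{mi}*\Pi_I\T_{ij}f\Big)=\sum_j\kappa_j\Pi_I\T_{jj}f=\T(\chi)f.\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{blocks}}

The orthogonal decomposition was constructed in Section 5. Proposition \ref{transfer} gives \eqref{eigen} for $\chi$ outside a countable set. The operator $\T(\chi)$ is holomorphic in $\chi$, so part (1) follows.

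By Proposition \ref{straight}, $\cF_{I,\Omega}\cong(\cF/\cN)_\Omega$. By Corollary \ref{structure}(ii), $\cF$ is the tensor product over $\rho$ of the algebras $\bigoplus_k\mathcal A_k(q^r,t^r)$. The space $\cN$ is spanned by the relations in which $a$ is a generator $y^\lambda$, and $\tau$ multiplies such a generator by $y^{nd/r}$. This proves Theorem \ref{blocks}.

For part (3), note that $\cF_I=\bigotimes_{\alpha\in I}\cF_\alpha$, and use Corollary \ref{structure}(i). A string of length $m$ in the class $\rho$ is allowed at exactly $m\,nd/r$ slopes in $[0,n)$. This gives the stated generating function.

For part (2), Theorem \ref{blocks} reduces us to a single module $\mathfrak V_{n,k}(q,t)$. Suppose it has a nonzero linear form on which symmetric polynomials act by evaluation at a point $y$. Pull the form back along $y^\lambda\mapsto\mathcal R_\lambda$. We get a form $\ell$ on all Laurent polynomials, with nonempty support in the orbit $\mathfrak S_ky$. Write $P^\circ=P(y_k,y_1,\dots,y_{k-1})$. The defining relations say that
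\[
\ell(P)=\ell\big((y_1^nP)^\circ\big),
\]
so the support is stable under cyclic permutations. Next, \eqref{c} gives
\begin{equation}\label{S}
\frac{c(y_1,y_j)}{c(y_j,y_1)}=\prod_{\eta=t,\bar t,q}\frac{\eta y_1-y_j}{y_1-\eta y_j}.
\end{equation}
Put $A=\prod_{j>1}\prod_\eta(y_1-\eta y_j)$ and $B=\prod_{j>1}\prod_\eta(\eta y_1-y_j)$. Then \eqref{S} implies $\ell(AP)=\ell((BP)^\circ)$. Combining the two identities, $\ell((y_1^nA-B)P)=0$ for all $P$. So the first equation in \eqref{bae2} holds on the support, and by cyclic invariance all of them hold.

Finally, let $y$ be regular. All $c(y_i,y_j)$ are then finite and nonzero, so $\mathcal A_k$ is the unit ideal near $y$. Up to a scalar, the only form on $\mathcal A_k$ with eigenvalue $y$ is evaluation at $y$. If \eqref{bae2} holds, then \eqref{S} shows that evaluation kills the relations. Hence $\dim\cH_\sigma=1$. \qed

\begin{example}
Take $N=2$, $n=1$ and the block of two unramified characters. It contains three states, one for each plane partition of $2$. Regular solutions have $y_1y_2=1$, and $W=y_1+y_2$ satisfies
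\[
W^3-2W^2-(1+e_1)W+e_1+e_2+2=0,\qquad e_1=t+\bar t+q,\quad e_2=t^{-1}+\bar t^{-1}+q^{-1}.
\]
For $q=4$ and $s=\frac12$ the roots are approximately $1.746$, $2.668$ and $-2.414$. All three are regular, so they exhaust the block. The first is a scattering state. The other two are bound states, close to the values $\pm\frac52$ that belong to twists of the Steinberg representation.
\end{example}

\section{Conclusions}

The table compares the two models.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
 & $q$-boson chain & Tate curve\\
\hline
positions & sites $\mathbb Z/n\mathbb Z$ & slopes $\mathbb Q/n\mathbb Z$\\
integrals of motion & spherical Hecke algebra & Bernstein centre\\
Bethe roots & numbers $y_i$ & irreducible Weil representations $\sigma_i$\\
wave functions & Hall--Littlewood polynomials & distributions $J_\pi$\\
straightening rule & extended affine symmetric group & twisted cocentre of $\cF$\\
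\hline
\end{tabular}
\end{center}

Two questions are left open. First, the multiplicity of a non-regular solution of \eqref{bae2} is determined by the finite-dimensional module of Theorem \ref{blocks}, but we have no closed formula for it. Second, we have treated only the Hecke operators at $F$-rational points and for a minuscule coweight of rank one. By \eqref{eigen} they see only the twists of $\sigma$ by characters, so they do not separate all the spaces $\cH_\sigma$. We expect the Hecke operators at closed points of higher degree to act through the same action of the Bernstein centre, but we have not proved this.

\end{document}
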